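\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Hy{\mathbb{H}}
\def\Sp{\mathbb{S}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Conformally extremal metrics on tori]{Symmetry and uniqueness of conformally extremal metrics on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 58J50; Secondary 58E20, 53C43}
\keywords{First eigenvalue, conformal spectrum, harmonic maps, transitive family, Poincar\'e--Hopf theorem, Lam\'e equation.}

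\begin{abstract}
Let $\Phi$ be a harmonic map of spectral index one from a closed manifold $M$ into a sphere. We prove that, unless $\Phi$ takes values in a two-sphere, \emph{its energy density is invariant under a subgroup of codimension at most one of the isometry group of $M$}. The proof resembles the method of transitive families of G\'alvez and Mira. As an application, we solve the problem of maximizing the first Laplace eigenvalue in a conformal class on the two-torus. For every conformal class we compute the maximum, show that the maximal metric is unique up to scaling and translations, and classify all conformally extremal metrics.
\end{abstract}

\maketitle

\section{Introduction}

For a metric $g$ on a closed surface, let $\bar\lambda_1(g)$ be the product of its area and the first positive eigenvalue of its Laplacian. Two classical theorems describe the metrics that make this number as large as possible.

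Hersch's theorem \cite{He} says that \emph{the round metrics maximize $\bar\lambda_1$ on the sphere}. One composes the identity map with a M\"obius transformation so that its coordinates have mean value zero, and uses these coordinates as test functions. Li and Yau \cite{LY} extended the argument to conformal maps from any surface into a sphere.

Nadirashvili's theorem \cite{Na} says that \emph{the flat equilateral metric maximizes $\bar\lambda_1$ on the torus}. But the torus, unlike the sphere, has a two-parameter family of conformal classes, and each of them has its own sharp constant
\[
\Lambda_1([g_0])=\sup\{\bar\lambda_1(g): g\in[g_0]\}.
\]
The problem of finding this constant was studied by El Soufi, Ilias and Ros \cite{EIR}. Its value has been known only along a curve in the moduli space, where the flat metric is maximal. Off that curve the flat metric is never maximal \cite{Ka}, and Morozov \cite{Mo} recently constructed a rotationally symmetric metric that does better. The main obstacle to a solution has been that maximal metrics were not known to have any symmetry.

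In this paper we prove a general symmetry theorem for the harmonic maps that arise in such maximization problems. It holds on any closed manifold. The strategy resembles that of the solution by G\'alvez and Mira \cite{GM} of the Hopf uniqueness problem: select a unique \emph{candidate} from a transitive family at each point of a closed surface, and use the comparison to build a field whose zeros contradict the Poincar\'e--Hopf theorem.

Our main application is the solution of the above problem for all conformal classes on the torus (Theorem \ref{thm:tori}). We prove that each class contains at most one non-flat conformally extremal metric, up to scaling and translations. When it exists, it is Morozov's metric and it is the unique maximizer. This gives $\Lambda_1$ in terms of elliptic integrals. Nadirashvili's theorem follows from the formula (Corollary \ref{cor:mono}).

The symmetry theorem is stated in Section 2 and proved in Section 3. Section 4 contains its first consequences, and Section 5 treats the conformal eigenvalue of tori.

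\section{The general symmetry theorem}

\subsection{Statement of the result}

Let $M$ be a closed connected Riemannian manifold, and let $\Phi:M\to\Sp^n\subset\R^{n+1}$ be a smooth non-constant harmonic map. Thus
\begin{equation}\label{harm}
\Delta\Phi+q\,\Phi=0,\qquad q:=|d\Phi|^2 .
\end{equation}
In particular $\int_M q\,\Phi=0$. We call $q$ the \emph{density} of $\Phi$.

\begin{definition}
We say that $\Phi$ has \emph{(spectral) index one} if
\begin{equation}\label{ind}
\cQ(f):=\int_M\left(|\nabla f|^2-qf^2\right)\geq 0\qquad\text{whenever}\quad\int_M qf=0 .
\end{equation}
\end{definition}

The functions in \eqref{ind} are those $\cQ$-orthogonal to the constants, and $\cQ(1)<0$. So \eqref{ind} means that $-\Delta-q$ has exactly one negative eigenvalue. If equality holds in \eqref{ind}, then $\Delta f+qf$ is a constant multiple of $q$, and integration shows that $\Delta f+qf=0$.

Our candidates are the M\"obius transforms of $\Phi$. We parametrize them by the hyperbolic space
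\[
\Hy=\{p=(p_0,p')\in\R\times\R^{n+1}: p_0=\sqrt{1+|p'|^2}\},
\]
with metric $g_{\Hy}$ and origin $o=(1,0)$. For $\omega\in\Sp^n$, let $B_\omega(p)=\log(p_0-\langle p',\omega\rangle)$ be the Busemann function. We recall that
\begin{equation}\label{bus}
|\nabla B_\omega|=1,\qquad \Hess B_\omega=g_{\Hy}-dB_\omega^2,\qquad \Hess p_0=p_0\,g_{\Hy}.
\end{equation}
The map $\gamma_p(\omega)=-\nabla B_\omega(p)$ is a conformal diffeomorphism from $\Sp^n$ onto the unit sphere of $T_p\Hy$. It multiplies lengths by $e^{-B_\omega(p)}$, and $\gamma_o$ is the identity.

\begin{definition}
The \emph{candidates} of $\Phi$ are the maps $\Phi_p=\gamma_p\circ\Phi$, $p\in\Hy$. A \emph{weight} is a smooth function $\rho\geq0$ on $M$ that is not identically zero. A candidate is \emph{balanced} for $\rho$ if $\int_M\rho\,\Phi_p=0$.
\end{definition}

The family of candidates is transitive in the following sense. This is Hersch's lemma, in the form given in \cite{DE,BCG}.

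\begin{lemma}\label{lem:trans}
For each weight $\rho$ there is exactly one $c(\rho)\in\Hy$ such that $\Phi_{c(\rho)}$ is balanced for $\rho$. The point $c(\rho)$ varies smoothly along smooth families of weights.
\end{lemma}

\begin{proof}
Each fiber $\Phi^{-1}(\omega)$ has measure zero. Otherwise $\Phi-\omega$ would vanish to infinite order at a density point, and since $|\Delta\Phi|\leq C|d\Phi|$, unique continuation \cite{Ar} would make $\Phi$ constant.

The balanced candidates correspond to the critical points of the function $p\mapsto\int_M B_{\Phi(x)}(p)\rho(x)\,dx$. By \eqref{bus} and the previous paragraph, its Hessian is positive definite, and its derivative along any unit speed geodesic ray tends to $\int_M\rho>0$. So it has a unique critical point. Smoothness follows from the implicit function theorem.
\end{proof}

Let $G$ be a compact connected group of isometries of $M$, and let $G_q$ be the closed subgroup of those $\psi\in G$ with $q\circ\psi=q$. Our general result is the following.

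\begin{theorem}\label{main1}
Let $\Phi:M\to\Sp^n$ be a harmonic map of index one whose image spans a linear subspace of dimension at least four. Then $G_q$ has codimension at most one in $G$.
\end{theorem}

Equivalently, the orbit $\cO=\{q\circ\psi:\psi\in G\}$, which is a closed connected manifold, is a point or a circle. To prove this we compare $\Phi$ with the candidate selected by each point of $\cO$. The comparison is made through the energy
\[
h(p):=\int_M|d\Phi_p|^2=\int_M e^{-2B_{\Phi(x)}(p)}\,q(x)\,dx .
\]
A function on $\Hy$ is called \emph{strictly $3$-convex} if its Hessian has positive trace on every three-dimensional subspace of every tangent space.

\begin{theorem}\label{main2}
Let $\Phi:M\to\Sp^n$ be any harmonic map of index one. Then $dh(o)=0$, and the smooth map $c:\cO\to\Hy$ has the following properties:
\begin{enumerate}
\item $h(c(\rho))\geq h(o)$ for all $\rho\in\cO$. If equality holds, then $|d\Phi_{c(\rho)}|^2=\rho$.
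\item $c(\rho)=o$ if and only if $\rho=q$.
\item A Killing field $X$ with $\int_M q\,X(\Phi)=0$ satisfies $X(q)\equiv0$. As a consequence, $c$ is an immersion at $q$.
\end{enumerate}
If the image of $\Phi$ spans a subspace of dimension at least four, then $-h$ is strictly $3$-convex.
\end{theorem}

\subsection{Discussion of the result}

The hypothesis on the image cannot be dropped. A M\"obius transformation of $\Sp^2$ has index one, and unless it is an isometry, the orbit of its density under the rotation group is a two-sphere. The conclusion cannot be improved either, since in Section 5 we will meet examples for which $\cO$ is a circle.

For minimal immersions of surfaces by first eigenfunctions, Montiel and Ros \cite{MR} proved that the induced metric is unique in its conformal class, and hence invariant under the conformal group (the round sphere being the exception). See \cite{CKM} for the branched case. Their argument combines item (1) of Theorem \ref{main2} with the inequality $h\leq h(o)$ of Li and Yau. That inequality uses conformality and is false for general harmonic maps. Here it is replaced by the $3$-convexity of $-h$ and a topological argument.

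Let us compare our argument with \cite{GM}. There, a transitive family provides exactly one candidate surface through each tangent plane. Comparing a solution with its candidates gives a tensor $\sigma$. Ellipticity determines the local behavior of $\sigma$ at its zeros, and the Poincar\'e--Hopf theorem does the rest. In our setting the closed surface is the orbit $\cO$, tangency is replaced by balancing, and the zeros are controlled by \eqref{ind}. So our proof parallels the scheme of \cite{GM}, but does not use their theorem, which concerns a single elliptic equation.

Two other ingredients are classical. The Hessian of $h$ at $o$ is the second variation of energy along conformal vector fields, as in Leung \cite{Le}. The use of Morse theory for partially convex functions goes back to Andreotti and Frankel \cite{AF}, Sha \cite{Sh} and Wu \cite{Wu}.

\section{Proof of the general symmetry theorem}

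We begin with Theorem \ref{main2}. Since $\nabla B_\omega(o)=-\omega$, we have $\nabla h(o)=2\int_M q\,\Phi=0$. The same identity shows that $c(q)=o$.

Let $\rho\in\cO$ and $\Psi=\Phi_{c(\rho)}$. As $\rho$ differs from $q$ by an isometry, \eqref{ind} holds with $\rho$ in place of $q$. We apply it to the components of $\Psi$ in an orthonormal basis and add. Since $|\Psi|=1$, this gives
\[
h(c(\rho))\geq\int_M\rho=\int_M q=h(o).
\]
If equality holds, then $\Delta\Psi+\rho\Psi=0$, and the inner product with $\Psi$ gives $|d\Psi|^2=\rho$. This proves (1). If $c(\rho)=o$, then equality does hold and $\Psi=\Phi$. So $\rho=q$, which proves (2).

A Killing field $X$ commutes with $\Delta$, so \eqref{harm} gives
\begin{equation}\label{kill}
\Delta X(\Phi)+q\,X(\Phi)=-X(q)\,\Phi .
\end{equation}
Since $\langle X(\Phi),\Phi\rangle=0$, the values of $\cQ$ on the components of $X(\Phi)$ add up to zero. If $\int_M q\,X(\Phi)=0$, each of these values is non-negative, and so all of them vanish. Then the left side of \eqref{kill} is zero, and $X(q)\equiv0$.

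Now let $X$ belong to the Lie algebra of $G$, let $\psi_t$ be its flow, and put $\rho_t=q\circ\psi_t$. Suppose that $c(\rho_t)$ has zero derivative at $t=0$. Differentiating $\int_M\rho_t\,\Phi_{c(\rho_t)}=0$ we obtain
\[
0=\int_M X(q)\,\Phi=-\int_M q\,X(\Phi).
\]
Hence $X(q)\equiv 0$, that is, $X$ represents the zero vector of $T_q\cO$. This proves (3).

Finally, \eqref{bus} gives
\[
\Hess e^{-2B_\omega}=e^{-2B_\omega}\left(6\,dB_\omega^2-2\,g_{\Hy}\right).
\]
Let $V\subset T_p\Hy$ be three-dimensional, and let $\pi_V$ be the orthogonal projection onto $V$. Then
\[
{\rm tr}_V\Hess h=6\int_M\left(|\pi_V\Phi_p|^2-1\right)|d\Phi_p|^2\leq0 .
\]
By unique continuation, $\{q>0\}$ is dense in $M$. So equality forces $\Phi_p(M)\subset V$, and then $\Phi(M)$ lies in a round two-sphere of $\Sp^n$. The affine three-space that contains this sphere passes through the origin, because $\int_M q\,\Phi=0$. This completes the proof of Theorem \ref{main2}.

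\medskip

We turn to Theorem \ref{main1}. Our first task is to replace $h(o)-h$ by a proper Morse function. Choose $R>1$ with $c(\cO)\subset\{p_0<R\}$, and then $\varepsilon>0$ so small that $-h-\varepsilon p_0$ is strictly $3$-convex on the compact set $\{p_0\leq R+1\}$. Let $\chi$ be a smooth convex function that vanishes on $(-\infty,R]$ and has $\chi'\geq\varepsilon$ on $[R+1,\infty)$. By \eqref{bus}, $\Hess\chi(p_0)\geq\chi'(p_0)\,p_0\,g_{\Hy}$. Therefore
\[
F:=h(o)-h-\varepsilon(p_0-1)+\chi(p_0)
\]
is strictly $3$-convex on all of $\Hy$. We take $\chi$ to grow so fast that $F\to+\infty$ at infinity. We have $F(o)=0$, $dF(o)=0$ and, by item (1) of Theorem \ref{main2},
\begin{equation}\label{below}
F\circ c\leq-\varepsilon\,(p_0\circ c-1).
\end{equation}

It follows from \eqref{below} that $\Hess F(o)$ is negative definite on $\Pi:=dc(T_q\cO)$. By item (3), $\dim\Pi=\dim\cO$. So strict $3$-convexity implies that $\dim\cO\leq2$.

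Assume from now on, seeking a contradiction, that $\cO$ is a surface. The two lowest eigenvalues of $\Hess F(o)$ are negative, and the sum of the three lowest is positive. Hence $o$ is a non-degenerate critical point of index two. Also, $F<0$ on $c(\cO)\setminus\{o\}$, by \eqref{below}. Thus we can perturb $F$ outside a small neighborhood of $o$, by an arbitrarily small amount in the strong $C^2$ topology, so that it becomes a Morse function and keeps the following properties: it is strictly $3$-convex, it tends to $+\infty$ at infinity, and
\[
c(\cO)\subset Y:=\{F\leq0\}.
\]

Every critical point of $F$ has index at most two. Write $Y_t=\{F\leq t\}$, and choose $\delta>0$ so that $(0,\delta]$ contains no critical value. Then $Y$ is a deformation retract of $Y_\delta$. For any regular value $t>\delta$, the set $Y_t$ is obtained from $Y_\delta$, up to homotopy, by attaching cells of dimension at most two; see \cite[\S3]{Mi}. Letting $t\to\infty$ we get $H_3(\Hy,Y;\Z_2)=0$. Since $\Hy$ is contractible,
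\begin{equation}\label{hom}
H_2(Y;\Z_2)=0 .
\end{equation}

Take Morse coordinates $(\xi,\eta)\in\C\times\R^{n-1}$ on a neighborhood $\mathcal U$ of $o$, so that $F=-|\xi|^2+|\eta|^2$. On $Y\cap\mathcal U$ we have $|\eta|\leq|\xi|$, and so $\xi$ vanishes there only at $o$. We glue the trivial complex line bundles over $Y\setminus\{o\}$ and $Y\cap\mathcal U$, using $\xi$ as transition function. The resulting bundle $L\to Y$ has a continuous section that equals $1$ in the first trivialization and $\xi$ in the second. Let $\sigma$ be its pull-back to a section of the plane bundle $c^*L\to\cO$.

By item (2) of Theorem \ref{main2}, the only zero of $\sigma$ is $q$. Since $\Hess F(o)$ is negative definite on $\Pi$, the restriction of $d\xi$ to $\Pi$ is injective. So $\xi\circ c$ is a local diffeomorphism at $q$, and this zero has index $\pm1$.

On the other hand, the Poincar\'e--Hopf theorem for plane bundles says that the sum of the indices of $\sigma$ is congruent modulo $2$ to
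\[
\langle w_2(c^*L),[\cO]\rangle=\langle w_2(L),c_*[\cO]\rangle,
\]
which is zero by \eqref{hom}. This contradiction proves Theorem \ref{main1}.

We used $\Z_2$ coefficients only to allow for non-orientable orbits. When $\cO$ is a torus, the same argument over $\Z$ shows that $c^*L$ is trivial, and $\sigma$ is simply a vector field on a torus with a single zero, of index $\pm1$.

\section{Geometric applications}

For semisimple groups no symmetry is lost at all.

\begin{corollary}
In the conditions of Theorem \ref{main1}, assume that $G$ is semisimple. Then $q$ is $G$-invariant. If in addition $G$ acts transitively, the components of $\Phi$ lie in the first eigenspace of the Laplacian of $M$.
\end{corollary}

\begin{proof}
In a Lie algebra with an invariant inner product, a subalgebra of codimension one is an ideal. A semisimple Lie algebra has no such ideal, so $G_q=G$. In the transitive case $q$ is constant, and by \eqref{harm} and \eqref{ind} it is the first positive eigenvalue of $M$.
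\end{proof}

On a two-dimensional torus, no hypothesis on the image is needed.

\begin{corollary}\label{cor:sym}
Let $T$ be a flat two-torus, and let $\Phi:T\to\Sp^n$ be a harmonic map of index one. Then its density $q$ is invariant under a circle of translations of $T$.
\end{corollary}

\begin{proof}
Take $G=T$. A closed subgroup of $T$ of positive dimension contains a circle. So, by Theorem \ref{main1}, we may assume that $\Phi$ takes values in $\Sp^2$. The Hopf differential $\langle\Phi_z,\Phi_z\rangle$ is holomorphic, and hence constant.

Suppose first that it is zero. Then $\Phi$ is a branched conformal covering, and all its candidates have energy $8\pi|\deg\Phi|$. By item (1) of Theorem \ref{main2}, each translate of $q$ is the density of a candidate, and so has the same zeros as $q$. This is impossible, since the branch set of $\Phi$ is finite and non-empty.

Thus, after a similarity, $\langle\Phi_x,\Phi_y\rangle=0$ and $|\Phi_x|^2-|\Phi_y|^2=1$. We finish with a variant of an argument of Ritor\'e and Ros \cite{RR}. Put $v_1=\Phi_x/|\Phi_x|$ and $v_2=\Phi\times v_1$. There is a smooth function $\varphi$ on $T$ such that
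\[
\Phi_x=\cosh\varphi\;v_1,\qquad\Phi_y=\sinh\varphi\;v_2,\qquad q=\cosh2\varphi .
\]
The $v_2$-components of $\Phi_{xy}=\Phi_{yx}$ and of \eqref{harm} give $\langle dv_1,v_2\rangle=\varphi_x\,dy-\varphi_y\,dx$. Taking the exterior derivative we get $2\Delta\varphi+\sinh2\varphi=0$. Hence $f=\tanh2\varphi$ satisfies $qf=-2\Delta\varphi$. So $\int_T qf=0$, and
\[
0\leq\cQ(f)=4\int_T\left(q^{-4}-q^{-2}\right)|\nabla\varphi|^2=-\int_T q^{-4}|\nabla q|^2 .
\]
Therefore $q$ is constant.
\end{proof}

\section{The conformal eigenvalue of tori}

Let $T_{a,b}=\R^2/\big(\Z(1,0)+\Z(a,b)\big)$, with the flat metric $g_0=dx^2+dy^2$. Every Riemannian two-torus is conformally diffeomorphic to $T_{a,b}$ for exactly one pair $(a,b)$ in
\[
\cM=\{(a,b):\ 0\leq a\leq1/2,\ b>0,\ a^2+b^2\geq1\}.
\]
For these pairs $\bar\lambda_1(g_0)=4\pi^2/b$. We write $\Lambda_1(a,b)$ for the supremum of $\bar\lambda_1$ over the smooth metrics conformal to $g_0$.

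We call a metric \emph{conformally extremal} if it is a positive constant multiple of $q\,g_0$, where $q$ is the density of a harmonic map of index one into some sphere. A priori, $q$ may have zeros. By \eqref{harm} and \eqref{ind}, the first positive eigenvalue of $q\,g_0$ is $1$, and so $\bar\lambda_1(q\,g_0)=\int q$. We will use two known results.

\begin{enumerate}
\item[(A)] A smooth metric that maximizes $\bar\lambda_1$ in its conformal class is conformally extremal (El Soufi and Ilias \cite{EI1,EI2}).
\item[(B)] For each conformal class on a closed surface there is a harmonic map of index one into some sphere with $\int q=\Lambda_1$ (Petrides \cite{Pe}; see also Nadirashvili and Sire \cite{NS}, and Karpukhin and Stern \cite{KS}).
\end{enumerate}

El Soufi, Ilias and Ros \cite{EIR} showed that $g_0$ is maximal in its class when $a^2+b^2=1$. Karpukhin \cite{Ka} proved that it is not maximal when $a^2+b^2>1$. In that range, upper bounds for $\Lambda_1(a,b)$ were obtained by Hersch's method in \cite{EIR,Kan}, and a lower bound comes from the metrics of \cite{Mo}.

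To state the answer, let $\sn,\cn,\dn$ be the Jacobi elliptic functions with parameter $m\in[0,1)$, the square of the modulus. Let $K$ and $E$ be the corresponding complete elliptic integrals. The Lam\'e operator
\[
\cL_m=-\frac{d^2}{du^2}-2\dn^2u
\]
has period $2K$. Let $\nu_0=\nu_0(m)$ be its second lowest $2K$-periodic eigenvalue. Let $\nu_1=\nu_1(m,a)$ be its lowest eigenvalue under the condition $w(u+2K)=e^{-2\pi ia}w(u)$.

\begin{theorem}\label{thm:tori}
Let $(a,b)\in\cM$. There is a unique $m\in[0,1)$ such that
\begin{equation}\label{eqm}
K^2(\nu_0-\nu_1)=\pi^2b^2,
\end{equation}
and $m=0$ if and only if $a^2+b^2=1$. For this value of $m$,
\[
g_{a,b}=\left(2\dn^2\!\Big(\frac{2Ky}{b}\Big)+\nu_0\right)(dx^2+dy^2)
\]
is a smooth metric on $T_{a,b}$, and the following assertions hold.
\begin{enumerate}
\item Up to scaling and translations, the conformally extremal metrics on $T_{a,b}$ are exactly $g_0$ and $g_{a,b}$.
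\item Every smooth metric $g$ conformal to $g_0$ satisfies
\begin{equation}\label{value}
\bar\lambda_1(g)\leq\Lambda_1(a,b)=\frac{4K\,(2E+K\nu_0)}{b},
\end{equation}
with equality if and only if $g$ is a constant multiple of a translate of $g_{a,b}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use standard Floquet theory, for which we refer to \cite{Ea}. We also use that if $w''+Pw=0$, with $P$ real and $w$ possibly complex or vector valued, then $r=|w|^2$ satisfies
\begin{equation}\label{third}
r'''+4Pr'+2P'r=0 .
\end{equation}

\medskip
{\bf Step 1:} \emph{The eigenfunctions of $\cL_m$.} We recall Hermite's solution of the Lam\'e equation. Let $m\in(0,1)$. The functions $\dn,\cn,\sn$ solve $\cL_mw=\nu w$ with $\nu=m-2,\,-1,\,m-1$, respectively. By counting zeros, these are the lowest periodic eigenvalue and the two lowest antiperiodic ones. Hence
\begin{equation}\label{order}
m-2\leq\nu_1\leq-1<m-1<\nu_0 ,
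\end{equation}
where $\nu_1=m-2$ only for $a=0$, and $\nu_1=-1$ only for $a=1/2$.

The function $D=\dn^2$ satisfies $D'^2=4D(1-D)(D-1+m)$. It follows that, for a constant $\zeta$, the function $D-\zeta$ solves \eqref{third} with $P=2D+\nu$ if and only if
\begin{equation}\label{zeta}
\zeta=\nu+2-m .
\end{equation}
Assume \eqref{zeta}, with $\zeta\in(0,1-m)\cup(1,\infty)$. Then $r=|D-\zeta|$ is positive, and
\[
\tfrac12rr''-\tfrac14r'^2+(2D+\nu)r^2=C^2,\qquad C:=\sqrt{\zeta(\zeta-1)(\zeta-1+m)}>0 .
\]
This identity says that
\begin{equation}\label{bloch}
w=\sqrt r\,\exp\Big(iC\int_0^u\frac{du}{r}\Big)
\end{equation}
solves $\cL_mw=\nu w$. Thus $w,\bar w$ are independent Floquet solutions, with conjugate multipliers of modulus one.

Put $\zeta_j=\nu_j+2-m$. By \eqref{order}, $\zeta_0>1$ and $0\leq\zeta_1\leq1-m$. We conclude that $\nu_0$ is a double eigenvalue, and has a complex eigenfunction of squared modulus $\zeta_0-D$. Likewise, $\nu_1$ is simple, and has an eigenfunction of squared modulus $D-\zeta_1$. For $a=0$ and $a=1/2$ the latter is $\dn$ and $\sqrt m\cn$, respectively.

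\medskip
{\bf Step 2:} \emph{Solution of \eqref{eqm}.} Let $t=t(m)\in[0,1)$ be the nome, which has positive derivative. By \cite[(22.11.13)]{DLMF},
\[
U_m(s):=8K^2\dn^2(2Ks)-8KE=16\pi^2\sum_{j\geq1}\frac{j\,t^j}{1-t^{2j}}\cos2\pi js .
\]
So $U_m$ has period one and mean value zero, and its Fourier coefficients increase with $m$. Denoting by a dot the derivative in $m$, we get
\[
S:=\int_0^1U_m\dot U_m\,ds>0\qquad(0<m<1).
\]

The eigenvalues of $-d^2/ds^2-U_m$ that correspond to $\nu_0,\nu_1$ are $e_j=4K^2\nu_j+8KE$. By Step 1, they have eigenfunctions $\psi_0,\psi_1$ of unit norm in $L^2(0,1)$ with
\begin{equation}\label{dens}
|\psi_0|^2=1-\alpha_0U_m,\qquad|\psi_1|^2=1+\alpha_1U_m,\qquad\alpha_0,\alpha_1>0 .
\end{equation}
Both eigenvalues have constant multiplicity for $m\in(0,1)$. So they are smooth in $m$, and $\dot e_j=-\int_0^1\dot U_m|\psi_j|^2ds$. That is,
\begin{equation}\label{deriv}
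\dot e_0=\alpha_0S>0,\qquad\dot e_1=-\alpha_1S<0 .
\end{equation}

Equation \eqref{eqm} reads $e_0-e_1=4\pi^2b^2$. Its left side is continuous and strictly increasing on $[0,1)$. At $m=0$ we have $e_0=4\pi^2$ and $e_1=4\pi^2a^2$. By \eqref{order}, $e_0-e_1\geq4K^2m\to\infty$ as $m\to1$. Therefore, for $a\in[0,1/2]$ and $b>0$, equation \eqref{eqm} has a solution if and only if $a^2+b^2\geq1$. The solution is unique, and it is zero exactly when $a^2+b^2=1$.

\medskip
{\bf Step 3:} \emph{Weights that depend on one variable.} In this step $a\in[0,1/2]$ and $b>0$ are arbitrary. Let $q=q(y)$ be a weight on $T_{a,b}$, and put
\[
s=y/b,\qquad W(s)=b^2q(bs),\qquad\cH=-\frac{d^2}{ds^2}-W,\qquad\kappa=4\pi^2b^2 .
\]
Let $\mu(\theta)$ be the lowest eigenvalue of $\cH$ under the condition $w(s+1)=e^{-2\pi i\theta}w(s)$. The function $\mu$ is even, has period one, and is strictly increasing on $[0,1/2]$. Also $\mu(0)<0$. Let $\mu_*$ be the second lowest periodic eigenvalue of $\cH$.

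For $k\in\Z$, the function $w(s)e^{2\pi ikx}$ is defined on $T_{a,b}$ if and only if $w(s+1)=e^{-2\pi ika}w(s)$. On such functions $b^2(-\Delta-q)$ acts as $\cH+\kappa k^2$. So \eqref{ind} is equivalent to
\begin{equation}\label{crit}
\mu_*\geq0,\qquad\mu(ka)+\kappa k^2\geq0\quad\text{for all }k\neq0 .
\end{equation}
We claim that
\begin{equation}\label{claim}
\text{if $\mu_*=0$ and $\mu(a)\geq-\kappa$, then $\mu(\theta)\geq-2\kappa$ for every $\theta$.}
\end{equation}
Indeed, let $\phi_0>0$ and $\phi$ be real periodic eigenfunctions of unit norm for $\mu(0)$ and $\mu_*=0$. Choose a point $s_0$ where $|\phi/\phi_0|$ is largest, and let $\tau=\phi(s_0)/\phi_0(s_0)$. Then $|\tau|\geq1$. The function $\phi-\tau\phi_0$ vanishes at both ends of $[s_0,s_0+1]$, so its restriction to this interval is a test function for the antiperiodic problem. Hence
\[
-\kappa\leq\mu(a)\leq\mu(1/2)\leq\frac{\tau^2}{1+\tau^2}\,\mu(0)\leq\frac{\mu(0)}2 ,
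\]
which proves \eqref{claim}.

\medskip
{\bf Step 4:} \emph{Both metrics are conformally extremal.} For $g_0$ we take the map $e^{2\pi iy/b}$ into $\Sp^1$. If $m=0$, then $g_{a,b}$ is a multiple of $g_0$. So let $m>0$, and take
\[
W=U_m+e_0=4K^2\left(2\dn^2(2Ks)+\nu_0\right),\qquad q(y)=b^{-2}\,W(y/b).
\]
By \eqref{dens}, the map
\begin{equation}\label{model}
\Phi(x,y)=\frac{\big(\sqrt{\alpha_1}\,\psi_0(s),\ \sqrt{\alpha_0}\,\psi_1(s)\,e^{2\pi ix}\big)}{\sqrt{\alpha_0+\alpha_1}}
\end{equation}
sends $T_{a,b}$ into $\Sp^3\subset\C^2$. Since $e_0-e_1=\kappa$, it satisfies $\Delta\Phi+q\Phi=0$. Thus it is harmonic with density $q$. Moreover $q>0$, because $\psi_1$ and $\psi_1'$ have no common zero.

Here $\mu_*=0$ and $\mu(a)=-\kappa$. So \eqref{crit} follows from \eqref{claim}, and $\Phi$ has index one. Therefore $g_{a,b}$ is a smooth conformally extremal metric, and by \eqref{deriv}
\begin{equation}\label{beat}
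\bar\lambda_1(g_{a,b})=\int_{T_{a,b}}q=\frac{e_0}{b}>\frac{4\pi^2}{b}=\bar\lambda_1(g_0).
\end{equation}

\medskip
{\bf Step 5:} \emph{There are no others.} Let $\Phi$ be a harmonic map of index one from a flat two-torus into $\Sp^n$, with non-constant density $q$. By Corollary \ref{cor:sym}, $q$ is constant in the direction of a primitive lattice vector. After a similarity, we may assume that the torus is $T_{a,b}$ with $a\in[0,1/2]$, $b>0$, and that $q=q(y)$. We do not know yet that this pair $(a,b)$ lies in $\cM$. We use the notation of Step 3.

Expand $\Phi=\sum_kw_k(s)e^{2\pi ikx}$, where $w_{-k}=\bar w_k$ and $\cH w_k=-\kappa k^2w_k$. If $w_0\equiv0$, integration in $x$ gives $\int q\,\Phi_y=0$. Then $q$ would be constant, by item (3) of Theorem \ref{main2}. So $0$ is a periodic eigenvalue of $\cH$, and \eqref{crit} gives $\mu_*=0$. Now \eqref{claim} shows that $w_k\equiv0$ for $|k|\geq2$.

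Put $r_1=2|w_1|^2$. Since $|\Phi|=1$, Parseval's identity gives $|w_0|^2=1-r_1$. Thus $r_1$ solves \eqref{third} with $P=W-\kappa$, and $1-r_1$ solves it with $P=W$. Adding the two equations we get $W'=2\kappa r_1'$, that is,
\begin{equation}\label{affine}
W=2\kappa\,r_1+d
\end{equation}
for a constant $d$. In particular $w_1\not\equiv0$, and so $\mu(a)=-\kappa$ by \eqref{crit}.

Substituting \eqref{affine} in the equation for $r_1$ we find $W'''+6WW'=(4\kappa+2d)W'$. After two integrations, $W'^2$ is a cubic polynomial in $W$ with leading coefficient $-2$. As $W$ is periodic and not constant, its maximum and minimum are simple roots of this cubic, and the third root lies below both. Hence, after a translation in $s$,
\[
W(s)=\beta^2\left(2\dn^2(\beta s)+\nu\right)
\]
for some $m\in(0,1)$, $\beta>0$ and $\nu\in\R$. Since $W$ has period one, $\beta=2KN$ for an integer $N\geq1$. In the variable $u=\beta s$ we have $\cH=\beta^2(\cL_m-\nu)$.

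By \eqref{affine}, $|w_0|^2$ is a positive multiple of $\zeta-\dn^2u$ for some constant $\zeta$, and necessarily $\zeta\geq1$. Then \eqref{zeta} gives $\nu\geq m-1>-1$. Therefore $\cn(\beta s)$ solves $\cH w=-\beta^2(1+\nu)w$, where the constant is negative. Its consecutive zeros are at distance $1/N$. If $N\geq2$, its restrictions to two consecutive nodal intervals would span a two-dimensional space of functions on $\R/\Z$ on which the quadratic form of $\cH$ is negative definite. This contradicts $\mu_*=0$.

So $\beta=2K$. Now $\mu_*=0$ means that $\nu=\nu_0$, and $\mu(a)=-\kappa$ is equation \eqref{eqm}. Since $m>0$, Step 2 shows that $a^2+b^2>1$. Thus $(a,b)$ is the point of $\cM$ that represents our torus, and $q\,g_0$ is a multiple of $g_{a,b}$.

It remains to account for the similarity used at the start. The only shortest non-zero vectors of the lattice are $\pm(1,0)$, so every conformal automorphism of $T_{a,b}$ changes $y$ into $\pm y+{\rm const}$. As $\dn$ is even, it takes $g_{a,b}$ to a translate of itself. This proves (1).

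\medskip
Finally, by (B) and (1), $\Lambda_1(a,b)$ is the larger of $\bar\lambda_1(g_0)$ and $\bar\lambda_1(g_{a,b})$. By \eqref{beat} it equals $e_0/b$, which is the value in \eqref{value}. The equality case follows from (A), (1) and \eqref{beat}.
\end{proof}

\begin{remark}
The metrics $g_{a,b}$ are due to Morozov \cite{Mo}, who described them with different parameters. For each class with $a^2+b^2>1$ he constructed an equivariant harmonic map into $\Sp^3$ that gives a conformally extremal metric with a larger value of $\bar\lambda_1$ than the flat one. By item (1) of Theorem \ref{thm:tori}, that metric is $g_{a,b}$. For rectangular tori he also proved that a maximal metric has to be this one, \emph{provided that it is rotationally symmetric}. What Theorem \ref{thm:tori} adds is the maximality and the classification, in every conformal class and with no symmetry assumption.

The numbers $\nu_0$ and $\nu_1$ are given by complete elliptic integrals of the third kind. By \eqref{bloch}, $\zeta_0>1$ and $\zeta_1\in(0,1-m)$ are the points where
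\[
\Theta(\zeta)=\sqrt{\zeta(\zeta-1)(\zeta-1+m)}\int_0^{2K}\frac{du}{|\zeta-\dn^2u|}
\]
equals $2\pi$ and $2\pi a$, respectively. In the extreme cases $a=0$ and $a=1/2$ we have $\nu_1=m-2$ and $\nu_1=-1$.
\end{remark}

We end by describing how the sharp constant varies over the moduli space. The last assertion below is Nadirashvili's theorem \cite{Na}, which was not used above.

\begin{corollary}\label{cor:mono}
On $\cM$, the function $\Lambda_1(a,b)$ is strictly increasing in $a$ and strictly decreasing in $b$. In particular, every metric on the torus satisfies $\bar\lambda_1\leq8\pi^2/\sqrt3$, with equality only for the flat equilateral metrics.
\end{corollary}

\begin{proof}
For fixed $m$, the eigenvalue $e_1$ is strictly increasing in $a$. So, for fixed $b$, the solution $m$ of \eqref{eqm} is strictly increasing in $a$. By \eqref{deriv}, the same is true of $\Lambda_1=e_0/b$.

Next we check that $\nu_0>0$ for $m\in(0,1)$. The value $\nu=0$ corresponds to $\zeta=2-m$. Put $A_1=1-m\cos^2\vartheta$ and $A_2=1-m\sin^2\vartheta$, so that $A_1+A_2=2-m$. The substitution $\sn u=\sin\vartheta$ gives
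\begin{align*}
\Theta(2-m)&=2\sqrt{1-m}\int_0^{\pi/2}\frac{1}{A_1}\sqrt{1+\frac{A_1}{A_2}}\;d\vartheta\\
&\leq2\sqrt{1-m}\int_0^{\pi/2}\Big(\frac1{A_1}+\frac1{2A_2}\Big)d\vartheta=\frac{3\pi}2 .
\end{align*}
So the real part of \eqref{bloch} for $\nu=0$ has, on average, at most $3/2$ zeros per period. A real eigenfunction for $\nu_0$ has two. By Sturm's comparison theorem, $\nu_0>0$.

Now apply \eqref{affine} to the map \eqref{model}. Here $r_1$ is a positive multiple of $\dn^2(2Ks)-\zeta_1$, with mean value $\alpha_0/(\alpha_0+\alpha_1)$. Hence
\[
d=4K^2(\nu_0+2\zeta_1)>0,\qquad e_0=\frac{2\kappa\,\alpha_0}{\alpha_0+\alpha_1}+d .
\]
For fixed $a$, the number $b$ increases with $m$, and $\Lambda_1^2=4\pi^2e_0^2/(e_0-e_1)$. By \eqref{deriv},
\[
\frac{\partial}{\partial m}\log\Lambda_1^2=S\left(\frac{2\alpha_0}{e_0}-\frac{\alpha_0+\alpha_1}{\kappa}\right)=-\frac{S\,(\alpha_0+\alpha_1)\,d}{\kappa\,e_0}<0 .
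\]
This proves the monotonicity in $b$. Consequently $\Lambda_1(a,b)\leq4\pi^2/\sqrt{1-a^2}\leq8\pi^2/\sqrt3$, with equality throughout only at $(a,b)=(1/2,\sqrt3/2)$. In that class the maximal metrics are flat, by Theorem \ref{thm:tori}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} A. Andreotti, T. Frankel, The Lefschetz theorem on hyperplane sections, \emph{Ann. of Math.} {\bf 69} (1959), 713--717.

\bibitem{Ar} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} {\bf 36} (1957), 235--249.

\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} {\bf 5} (1995), 731--799.

\bibitem{CKM} D. Cianci, M. Karpukhin, V. Medvedev, On branched minimal immersions of surfaces by first eigenfunctions, \emph{Ann. Global Anal. Geom.} {\bf 56} (2019), 667--690.

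\bibitem{DE} A. Douady, C.J. Earle, Conformally natural extension of homeomorphisms of the circle, \emph{Acta Math.} {\bf 157} (1986), 23--48.

\bibitem{Ea} M.S.P. Eastham, \emph{The spectral theory of periodic differential equations}, Scottish Academic Press, 1973.

\bibitem{EI1} A. El Soufi, S. Ilias, Extremal metrics for the first eigenvalue of the Laplacian in a conformal class, \emph{Proc. Amer. Math. Soc.} {\bf 131} (2003), 1611--1618.

\bibitem{EI2} A. El Soufi, S. Ilias, Laplacian eigenvalue functionals and metric deformations on compact manifolds, \emph{J. Geom. Phys.} {\bf 58} (2008), 89--104.

\bibitem{EIR} A. El Soufi, S. Ilias, A. Ros, Sur la premi\`ere valeur propre des tores, \emph{S\'emin. Th\'eor. Spectr. G\'eom.} {\bf 15} (1996--1997), 17--23.

\bibitem{GM} J.A. G\'alvez, P. Mira, Uniqueness of immersed spheres in three-manifolds, \emph{J. Differential Geom.} {\bf 116} (2020), 459--480.

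\bibitem{He} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris S\'er. A-B} {\bf 270} (1970), A1645--A1648.

\bibitem{Kan} F. Kang, On Berger's isoperimetric problem, preprint (2025).

\bibitem{Ka} M. Karpukhin, Second variation formula for eigenvalue functionals on surfaces, preprint (2025).

\bibitem{KS} M. Karpukhin, D. Stern, Min-max harmonic maps and a new characterization of conformal eigenvalues, \emph{J. Eur. Math. Soc.} {\bf 26} (2024); arXiv:2004.04086.

\bibitem{Le} P.F. Leung, On the stability of harmonic maps, in \emph{Harmonic maps}, Lecture Notes in Math. 949, Springer, 1982, 122--129.

\bibitem{LY} P. Li, S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, \emph{Invent. Math.} {\bf 69} (1982), 269--291.

\bibitem{Mi} J. Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

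\bibitem{MR} S. Montiel, A. Ros, Minimal immersions of surfaces by the first eigenfunctions and conformal area, \emph{Invent. Math.} {\bf 83} (1986), 153--166.

\bibitem{Mo} E. Morozov, Rotationally symmetric critical metrics for Laplace eigenvalues on tori in a conformal class, arXiv:2601.19196.

\bibitem{Na} N. Nadirashvili, Berger's isoperimetric problem and minimal immersions of surfaces, \emph{Geom. Funct. Anal.} {\bf 6} (1996), 877--897.

\bibitem{NS} N. Nadirashvili, Y. Sire, Conformal spectrum and harmonic maps, \emph{Mosc. Math. J.} {\bf 15} (2015), 123--140.

\bibitem{DLMF} F.W.J. Olver et al. (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press, 2010.

\bibitem{Pe} R. Petrides, Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces, \emph{Geom. Funct. Anal.} {\bf 24} (2014), 1336--1376.

\bibitem{RR} M. Ritor\'e, A. Ros, Stable constant mean curvature tori and the isoperimetric problem in three space forms, \emph{Comment. Math. Helv.} {\bf 67} (1992), 293--305.

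\bibitem{Sh} J.-P. Sha, $p$-convex Riemannian manifolds, \emph{Invent. Math.} {\bf 83} (1986), 437--447.

\bibitem{Wu} H. Wu, Manifolds of partially positive curvature, \emph{Indiana Univ. Math. J.} {\bf 36} (1987), 525--548.

\end{thebibliography}

\end{document}
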